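\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cN}{\mathcal N}
\newcommand{\AH}{\mathcal{AH}_0}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\F}{\mathbb F_2}
\newcommand{\e}{\varepsilon}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\gp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Normal subgroup lattices]{Normal subgroup lattices of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group without non-trivial finite normal subgroups, and let $H$ be an arbitrary group. We prove that every isomorphism between the lattices of normal subgroups of $G$ and $H$ is induced by a group isomorphism. Thus $G$ is determined among all groups by its lattice of normal subgroups, and the automorphism group of this lattice is $Out(G)$. As an application, we show that a finite volume hyperbolic manifold of dimension at least $3$ is determined by the partially ordered set of its regular covers.
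\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The normal subgroups of a group $G$, ordered by inclusion, form a lattice, which we denote by $\cN(G)$. An isomorphism of groups induces an isomorphism of their lattices. In particular, there is a natural homomorphism
\begin{equation}\label{nat}
Out(G)\longrightarrow Aut(\cN(G)).
\end{equation}
The automorphisms of $G$ that act trivially on $\cN(G)$ are called \emph{normal}.

The kernel of \eqref{nat} has been studied for a long time. It is trivial for non-abelian free groups by a theorem of Lubotzky \cite{Lub}, and also for non-trivial free products \cite{Nesh} and hyperbolic surface groups \cite{BKZ}. Minasyan and Osin \cite{MO} proved that it is trivial for all non-elementary relatively hyperbolic groups without non-trivial finite normal subgroups. Antol\'in, Minasyan and Sisto \cite{AMS} extended this to acylindrically hyperbolic groups.

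These theorems recover an automorphism from its action on the lattice. They leave open whether every symmetry of the lattice comes from an automorphism, and whether the group itself can be recovered. For general groups both answers are negative: every permutation of the primes gives an automorphism of $\cN(\Z)$, and all simple groups have the same lattice. The positive results known to us mostly concern abelian, nilpotent and finite groups; see \cite{Baer}, \cite[Section 9.1]{Sch} and \cite{Bre}.

Our aim is to answer both questions for groups with hyperbolic features. Let $\AH$ denote the class of acylindrically hyperbolic groups without non-trivial finite normal subgroups (definitions are recalled in Section \ref{prelim}). It contains the relatively hyperbolic groups mentioned above, and in particular all non-cyclic torsion-free hyperbolic groups and all non-trivial free products except $\Z/2\Z*\Z/2\Z$. It also contains the mapping class groups of closed orientable surfaces of genus at least $3$ and the groups $Out(F_n)$ for $n\ge 3$; see \cite{DGO,Osin}.

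\begin{thm}\label{main}
Let $G\in\AH$ and let $H$ be any group. For every lattice isomorphism $\Phi\colon\cN(G)\to\cN(H)$ there is a group isomorphism $\alpha\colon G\to H$ such that $\Phi(N)=\alpha(N)$ for all $N\lhd G$. It is unique up to an inner automorphism of $G$.
\end{thm}

The group $G$ need not be finitely generated or even countable. The map $\Phi$ is only assumed to be an isomorphism of ordered sets; no information about indices, commutators or quotient groups is given. The uniqueness statement is the theorem of \cite{MO,AMS}. The existence statement is, to our knowledge, new even for $G=H=F_2$.

\begin{cor}\label{cor1}
Every group $G\in\AH$ is determined among all groups by the lattice $\cN(G)$, and the map \eqref{nat} is an isomorphism. In particular, for $n\ge2$, the automorphism group of the set of $n$-generated marked groups, ordered by marked epimorphisms, is $Out(F_n)$.
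\end{cor}

The normal subgroups of a fundamental group correspond to connected regular covers, finite or infinite. Covers are ordered by the relation of factoring through one another, and we obtain the following geometric statement.

\begin{cor}\label{cor2}
\begin{enumerate}
\item[(a)] The automorphism group of the ordered set of regular covers of a closed orientable surface of genus at least $2$ is its extended mapping class group.
\item[(b)] Two complete finite volume hyperbolic manifolds of dimension at least $3$ are isometric if and only if their ordered sets of regular covers are isomorphic.
\end{enumerate}
\end{cor}

Finite normal subgroups must be excluded from Theorem \ref{main}, because $\cN(G\times S)$ does not depend on the choice of a non-abelian simple group $S$. However, every acylindrically hyperbolic group $G$ has a maximal finite normal subgroup $E(G)$, and the quotient by it can always be recovered.

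\begin{cor}\label{cor3}
If $G$ and $H$ are acylindrically hyperbolic and $\cN(G)\cong\cN(H)$, then $G/E(G)\cong H/E(H)$.
\end{cor}

The arguments of \cite{MO,AMS} start from a homomorphism and examine the images of individual elements. Here no map on elements is given, and $H$ comes with no action on a hyperbolic space. We construct $\alpha$ in two stages.

The first stage is algebraic. We choose a free normal subgroup $M\lhd G$ with a basis on which $Q=G/M$ acts freely up to conjugacy. The module $\F[Q]$ then occurs as a normal section of $G$, and $\Phi$ takes it to an $H$-module $W$. Using a section of $G$ isomorphic to a direct power of the infinite dihedral group, we make $W$ into a Boolean ring. We show that $Q$ acts simply transitively on the Stone space of this ring, commuting with $H$. This gives an epimorphism $H\to Q$ (Section \ref{local}). This stage uses the classical encoding of homomorphisms by their graphs, as in \cite{Baer}, and the Cohen--Lyndon theorem for Dehn fillings due to Sun \cite{Sun}. The sections involved are of the kind that appear in the wreath-like products of Chifan, Ioana, Osin and Sun \cite{CIOS}.

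Varying $M$, we embed $H$ in an inverse limit of Dehn fillings of $G$. The second stage, which is geometric, conjugates $H$ into $G$ (Section \ref{global}). The idea of passing to a limit over Dehn fillings is borrowed from Dahmani and Guirardel \cite{DG}, who used it to compare two relatively hyperbolic groups. In our setting the necessary boundedness comes from the lattice, by way of small cancellation theory.

\section{Preliminaries}\label{prelim}

\noindent{\bf Notation.} We write $\nc{S}$ for the normal closure of $S$ in the ambient group, and $\Gamma(G,X)$ for the Cayley graph of $G$ with respect to $X$. The restricted direct power of a group $A$ indexed by a set $Q$ is denoted by $A^{(Q)}$. For an isometry $g$ of a metric space, $\ell(g)=\lim d(x,g^nx)/n$ is its stable translation length. Two elements of a group are \emph{commensurable} if some non-zero powers of them are conjugate.

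\medskip\noindent{\bf Acylindrically hyperbolic groups.} An isometric action is \emph{acylindrical} if for every $\e$ there are $R,B$ such that, for any two points at distance at least $R$, at most $B$ elements move both of them by at most $\e$. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a hyperbolic space (see \cite[Theorem 1.1]{Osin}). We call a generating set $X$ of such a group $G$ \emph{admissible} if $\Gamma(G,X)$ is unbounded and hyperbolic and $G$ acts on it acylindrically.

We use the notation $\h$ of \cite{DGO} for hyperbolically embedded subgroups and families of subgroups. Free factors are hyperbolically embedded. The relation $\h$ is transitive and passes to subfamilies, and hyperbolically embedded subgroups are almost malnormal \cite[Section 4]{DGO}. Every $G\in\AH$ contains hyperbolically embedded free subgroups of all finite ranks \cite[Theorem 6.14]{DGO}.

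\begin{thm}[{\cite[Theorems 1.2 and 1.4]{Osin}}]\label{osin}
A group $G$ is acylindrically hyperbolic if and only if it has a proper infinite hyperbolically embedded subgroup. In this case $G$ has an admissible generating set. If $a$ has infinite order and $\gp a\h G$, this set can be chosen so that $a$ is loxodromic.
\end{thm}

\begin{rem}\label{crit}
A group with a proper infinite cyclic hyperbolically embedded subgroup $C$ belongs to $\AH$. Indeed, a finite normal subgroup centralizes a subgroup of finite index in $C$, so it lies in $C$ by almost malnormality.
\end{rem}

Let $G\in\AH$ and fix an admissible set $X$. Each loxodromic element $u$ lies in a unique maximal virtually cyclic subgroup
$$E_G(u)=\{t\in G\mid t^{-1}u^mt=u^{\pm m}\text{ for some }m\ge1\}.$$
If $u_1,\dots,u_k$ are pairwise non-commensurable loxodromic elements, then $\{E_G(u_1),\dots,E_G(u_k)\}\h(G,X)$, and this remains true when finitely many elements are added to $X$; see \cite[Theorem 6.8 and Corollary 4.27]{DGO} and \cite[Section 3]{AMS}.

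We call $u$ \emph{special} if it is loxodromic and $E_G(u)=\gp u$. A non-trivial normal subgroup $B\lhd G$ acts non-elementarily \cite[Lemma 7.1]{Osin}. The maximal finite subgroup normalized by $B$ is normal in $G$, and so is trivial. Hence $B$ contains arbitrarily many pairwise non-commensurable special elements \cite[Lemmas 5.5 and 5.6]{Hull}.

Suppose that $\{P_1,\dots,P_k\}\h(G,X)$, and put $\mathcal P=P_1\sqcup\dots\sqcup P_k$. In the next lemma, the \emph{components} of a path in $\Gamma(G,X\sqcup\mathcal P)$ are its edges with labels in $\mathcal P$. Two components are \emph{connected} if their labels belong to the same $P_j$ and their vertices lie in the same left coset of $P_j$.

\begin{lem}[{\cite[Lemma 4.21]{DGO}}]\label{paths}
There is a finite set $\Xi\subset\mathcal P$ with the following property. Consider paths whose labels contain no letters from $\Xi$ and no two adjacent letters from $X$, and whose successive components belong to different subgroups $P_j$. These paths are $(4,1)$-quasi-geodesics. Given $\e$ and $m$, if two such paths are sufficiently long and have $\e$-close initial points and $\e$-close terminal points, then $m$ consecutive components of one are connected, in order, to $m$ consecutive components of the other.
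\end{lem}

We also need the version for endomorphisms of the theorem on normal automorphisms.

\begin{thm}[{\cite[Theorem 1.7]{AMS}}]\label{ams}
Let $G\in\AH$ and let $\varphi\colon G\to G$ be a non-trivial homomorphism such that $\varphi(N)\le N$ for all $N\lhd G$. Then $\varphi$ is an inner automorphism.
\end{thm}

\noindent{\bf Dehn filling.} Part (a) below is contained in \cite[Theorem 7.19]{DGO}, and part (b) in \cite[Theorem 5.1]{Sun}.

\begin{thm}\label{fill}
Let $\{P_1,\dots,P_k\}\h G$ and let $S\subset G\setminus\{1\}$ be finite. There is a finite set $\mathcal F\subset G\setminus\{1\}$ such that, for any subgroups $K_j\lhd P_j$ disjoint from $\mathcal F$, the subgroup $L=\nc{K_1,\dots,K_k}$ has the following properties.
\begin{enumerate}
\item[(a)] $L\cap S=\emptyset$, $L\cap P_j=K_j$, and $\{P_1/K_1,\dots,P_k/K_k\}\h G/L$.
\item[(b)] $L$ is the free product of the subgroups $tK_jt^{-1}$, where $1\le j\le k$ and $t$ runs over a suitable left transversal of $P_jL$ in $G$.
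\end{enumerate}
\end{thm}

\noindent{\bf Small cancellation.} We use the geometric theory of Delzant and Gromov \cite{DeG}, in the form given in \cite[Sections 4 and 5]{Cou}. Let a group act on a $\delta$-hyperbolic length space $(Z,d)$, and let $v$ be a loxodromic element. Its \emph{cylinder} $Y_v$ is a quasi-convex subset that depends only on the two endpoints of $v$ and is at Hausdorff distance $O(\delta)$ from a quasi-axis of $v$. For $n\ge1$, consider the family of all pairs $(g\gp{v^n}g^{-1},gY_v)$. Let $\Delta$ be the supremum, over two distinct pairs, of the diameter of the intersection of the $5\delta$-neighbourhoods of their cylinders.

The \emph{cone-off} $(\dot Z,\dot d)$ of radius $\rho$ is obtained by attaching a hyperbolic cone of radius $\rho$ along the cylinder of each pair. The set $\dot Z\setminus Z$ is a disjoint union of open cones. If $x$ lies in one of them, then so does every point at distance less than $\dot d(x,Z)$ from $x$. For $x,y\in Z$ we have
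\begin{equation}\label{compare}
\dot d(x,y)\le d(x,y),\qquad d(x,y)\le\pi\sinh\big(\dot d(x,y)/2\big)\ \text{ if }\dot d(x,y)<2\rho.
\end{equation}

\begin{thm}[{\cite[Section 5]{Cou}; see also \cite[Theorem A.3]{CS}}]\label{sc}
There are universal positive constants $\delta_0,\delta_1,\Delta_0,\rho_0$ with the following property. Suppose that $\delta\le\delta_0$, $\Delta\le\Delta_0$, $\rho\ge\rho_0$ and $n\ell(v)\ge10\pi\sinh\rho$. Then $\dot Z/\nc{v^n}$ is a $\delta_1$-hyperbolic length space, and $\dot d(x,gx)\ge\rho/5$ for all $x\in Z$ and all $g\in\nc{v^n}\setminus\{1\}$.
\end{thm}

\section{Special elements and free normal subgroups}\label{special}

Throughout this section $G\in\AH$. In the first three lemmas an admissible set $X$ is fixed. The first is a variant of results in \cite[Sections 3 and 4]{MO} and \cite{AMS}, and is proved by the same method.

\begin{lem}\label{coset}
Let $1\ne B\lhd G$ and let $F$ be a finite set of loxodromic elements. Every coset $gB$ contains a special element that is not commensurable with any element of $F$. Moreover, $B$ is generated by such elements.
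\end{lem}

\begin{proof}
We may assume that the elements of $F$ are pairwise non-commensurable. Choose special elements $b,c,d\in B$ that are not commensurable with each other or with elements of $F$. Apply Lemma \ref{paths} to the family $\{E_G(f)\mid f\in F\cup\{b,c,d\}\}$ and the set $X\cup\{g^{\pm1}\}$. For large $n$, it applies to paths labelled by powers of the word $u=g\,b^nc^nd^n$, in which $b^n,c^n,d^n$ are single letters. Thus $u$ is loxodromic on the relative Cayley graph, and hence on $\Gamma(G,X)$. The elements of $F$ are elliptic on the relative Cayley graph, so they are not commensurable with $u$.

Let $t\in E_G(u)$, say $t^{-1}u^mt=u^{\pm m}$. Take $m$ large, and consider the path from $1$ labelled by $u^m$ and the path from $t$ labelled by $u^{\pm m}$. Four consecutive components of the first are connected to four consecutive components of the second. Among them is a $\gp b$-component followed by a $\gp c$-component, which forces the sign to be positive. The vertices between these two components on the two paths have the form $u^igb^n$ and $tu^jgb^n$. They lie in the same coset of $\gp b$ and in the same coset of $\gp c$, so they coincide. Therefore $t\in\gp u$, and $u$ is special.

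The elements of $B$ with the required properties generate a non-trivial subgroup $B_0\lhd G$. For $g\in B$, the coset $gB_0$ contains one of these elements by the first assertion. Hence $B_0=B$.
\end{proof}

We will often combine this lemma with the equality
\begin{equation}\label{coprime}
\nc u=\nc{u^m}\nc{u^{m+1}}.
\end{equation}

\begin{lem}\label{joins}
Let $a$ and $u$ be non-commensurable special elements. For all sufficiently large $m$, the subgroup $K=\nc{u^m}$ satisfies the following conditions:
\begin{enumerate}
\item[(a)] $G/K\in\AH$;
\item[(b)] $\bigcap_iK\nc{a^{n_i}}=K$ for every sequence $n_i\to\infty$.
\end{enumerate}
Consequently, for a fixed special element $a$, every normal subgroup of $G$ is a join of normal subgroups satisfying (a) and (b).
\end{lem}

\begin{proof}
Apply Theorem \ref{fill} to $\gp{u^m}\lhd\gp u$ and $1\lhd\gp a$. The image of $\gp a$ in $G/K$ is infinite cyclic and hyperbolically embedded. It is a proper subgroup, as the image of $u$ has order $m$. Remark \ref{crit} gives (a), and Theorem \ref{fill}(a) applied to $\gp a\h G/K$ gives (b). The last assertion follows from Lemma \ref{coset} and \eqref{coprime}.
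\end{proof}

\begin{lem}\label{suppl}
Let $1\ne B\lhd G$, let $t_1,\dots,t_k\in G$, and let $g\in G\setminus\{1\}$. There is $J\lhd G$ such that $g\notin J$ and $t_1,\dots,t_k\in BJ$.
\end{lem}

\begin{proof}
By Lemma \ref{coset}, there are $2k$ pairwise non-commensurable special elements $u_j,v_j\in t_jB$. Put $J=\nc{u_j^m,v_j^{m+1}\mid 1\le j\le k}$. For large $m$ we have $g\notin J$ by Theorem \ref{fill}. The subgroup $BJ$ contains $t_j^m$ and $t_j^{m+1}$, and hence $t_j$.
\end{proof}

We say that a subgroup $M\lhd G$ is \emph{framed} if $Q=G/M$ belongs to $\AH$ and $M$ has a free basis
$$\{x_{j,q}\mid 0\le j\le3,\ q\in Q\}$$
such that $gx_{j,q}g^{-1}$ is conjugate to $x_{j,gq}$ in $M$ for all $g\in G$ and all $j,q$.

\begin{prop}\label{framed}
There are an admissible generating set of $G$ and a special element $a$ such that $\nc{a^n}$ contains a framed subgroup for every $n\ge1$.
\end{prop}

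\begin{proof}
Let $P\h G$ be free with basis $a,b,c$. Then $\gp a\h G$, so $a$ is loxodromic for some admissible set, and it is special by almost malnormality. Given $n$, take a large integer $m$ and put
$$x_j=\prod_{k=(j+1)m+1}^{(j+2)m}a^{nk}\,b\,a^{nk}\,b^{-1},\qquad 0\le j\le3.$$
These words have length at least $2nm^2$ and are not proper powers. A piece contains at most one letter $b^{\pm1}$, so its length is at most $10nm+1$. Thus the condition $C'(1/6)$ holds. Let $K$ be the normal closure of the $x_j$ in $P$. By Greendlinger's lemma, $K$ avoids any given finite subset of $P\setminus\{1\}$ when $m$ is large. Hence Theorem \ref{fill} applies to the normal closure $M\le\nc{a^n}$ of $K$ in $G$. Since $\gp c$ is a proper free factor of $P/K\h G/M$, Remark \ref{crit} gives $G/M\in\AH$.

By the Cohen--Lyndon theorem for $C'(1/6)$ presentations \cite{CL}, $K$ is freely generated by elements $sx_js^{-1}$, where for each $j$ the element $s$ runs over a transversal of $K$ in $P$. By Theorem \ref{fill}(b), $M$ is freely generated by the elements $(ts)x_j(ts)^{-1}$, where $t$ runs over a left transversal of $PM$ in $G$. As $P\cap M=K$, the products $ts$ form a transversal of $M$ in $G$ for each $j$. It remains to set $x_{j,q}=(ts)x_j(ts)^{-1}$ for $q=tsM$.
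\end{proof}

\section{Commutators and abelian sections}\label{sections}

In this section and the next we fix $G\in\AH$, a group $H$, and a lattice isomorphism $\cN(G)\to\cN(H)$, written $N\mapsto N^*$. Being an isomorphism of ordered sets, it preserves arbitrary joins and intersections.

\begin{lem}\label{comm}
For all $A,B\lhd G$ we have $[A^*,B^*]\le[A,B]^*$.
\end{lem}

\begin{proof}
We may assume that $A,B\ne1$. Let $u\in A$ and $v\in B$ be non-commensurable special elements, and let $m,n$ be large. By Theorem \ref{fill}(b), $L=\nc{u^m,v^n}$ splits as $L_u*L_v$, where the normal closures of $L_u$ and $L_v$ in $L$ are $\nc{u^m}$ and $\nc{v^n}$. The intersection of these normal closures is the kernel of $L\to L_u\times L_v$, which is $[L_u,L_v]\le[A,B]$. Therefore
$$[\nc{u^m}^*,\nc{v^n}^*]\le\nc{u^m}^*\cap\nc{v^n}^*\le[A,B]^*.$$
The commutator of normal subgroups distributes over joins, so \eqref{coprime} gives $[\nc u^*,\nc v^*]\le[A,B]^*$. Now take the join over all $v$ for a fixed $u$, and then over all $u$, using Lemma \ref{coset} each time.
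\end{proof}

By a \emph{section} of $G$ we mean a group $U=A/B$, where $B\le A$ are normal in $G$, equipped with the conjugation action of $G$. We put $U^*=A^*/B^*$. The $G$-invariant subgroups $S\le U$ correspond bijectively to the $H$-invariant subgroups $S^*\le U^*$. If $U$ is abelian, then so is $U^*$ by Lemma \ref{comm}. In this case we use additive notation. The correspondence preserves arbitrary sums, intersections and direct sum decompositions of submodules.

Let $U_1\oplus\dots\oplus U_m$ be an abelian section, decomposed as a $G$-module. For a $G$-homomorphism $f\colon U_i\to U_j$ with $i\ne j$, the graph
$$\Gr(f)=\{u-f(u)\mid u\in U_i\}$$
is a complement to $U_j$ in $U_i\oplus U_j$. Hence $\Gr(f)^*$ is a complement to $U_j^*$ in $U_i^*\oplus U_j^*$. It is therefore the graph of a unique $H$-homomorphism $f^*\colon U_i^*\to U_j^*$.

\begin{lem}\label{graph}
Let $i,j,k$ be distinct and let $f\colon U_i\to U_j$ be a $G$-homomorphism.
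\begin{enumerate}
\item[(a)] We have $(\ker f)^*=\ker f^*$, and $f(S)^*=f^*(S^*)$ for every submodule $S\le U_i$. If $f$ is invertible, then $(f^{-1})^*=(f^*)^{-1}$.
\item[(b)] For a $G$-homomorphism $g\colon U_j\to U_k$ we have $(gf)^*=g^*f^*$.
\item[(c)] If $U_i\cong U_k$, then $(f+g)^*=f^*+g^*$ for every $G$-homomorphism $g\colon U_i\to U_j$.
\item[(d)] If $U_i\cong U_j\cong U_k$, then $(nU_j)^*=nU_j^*$ for all $n\ge1$, and $U_j^*$ is torsion-free whenever $U_j$ is.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from the identities
\begin{align*}
\ker f&=\Gr(f)\cap U_i,& f(S)&=(S+\Gr(f))\cap U_j,\\
\Gr(f^{-1})&=\Gr(f),& \Gr(gf)&=(\Gr(f)+\Gr(g))\cap(U_i+U_k),
\end{align*}
which hold for modules over any group. For (c), choose an isomorphism $e\colon U_i\to U_k$. The submodule $T=(\Gr(f)+U_k)\cap(\Gr(e)+U_j)$ consists of the elements $u-f(u)-e(u)$, so
$$\Gr(f+g)=(T+\Gr(ge^{-1}))\cap(U_i+U_j).$$
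The same computation in $H$ gives $(f+g)^*=f^*+(ge^{-1})^*e^*$, which is $f^*+g^*$ by (b). For (d), take $f$ invertible and apply (a) to $nf$, noting that $(nf)^*=nf^*$ by (c).
\end{proof}

\section{Reconstruction of proper quotients}\label{local}

This section is devoted to the proof of the following statement.

\begin{prop}\label{quot}
If $M\lhd G$ is framed, then there is an epimorphism $\psi\colon H\to G/M$ with kernel $M^*$ such that $\psi(K^*)=KM/M$ for all $K\lhd G$.
\end{prop}

Put $Q=G/M$ and regard $V=\F[Q]$ as a left $G$-module. Let $M_1$ be the subgroup generated by the squares in $M$. Then
$$M/M_1=V_0\oplus V_1\oplus V_2\oplus V_3,$$
where $q\mapsto x_{j,q}M_1$ defines a $G$-isomorphism $V\to V_j$, written $v\mapsto v_j$.

For $f\in\F[Q]$ and $i\ne j$, let $f_{ij}\colon V_i\to V_j$ be the $G$-homomorphism $v_i\mapsto(vf)_j$. By Lemma \ref{graph}, the isomorphisms $1_{ij}^*$ consistently identify all the $V_j^*$ with a single non-zero $H$-module $W$. We write $w_j$ for the copy of $w\in W$ in $V_j^*$. The formula $f_{ij}^*(w_i)=(wf)_j$ defines an element $wf\in W$. It does not depend on $i,j$, because $f_{ik}=1_{jk}f_{ij}$ and $f_{kj}=f_{ij}1_{ki}$. Parts (b) and (c) of the lemma show that $W$ becomes a right $\F[Q]$-module, and this structure commutes with the action of $H$. By part (a), each submodule $S\le V$ has a well-defined counterpart $S^*\le W$, and $(Vf)^*=Wf$.

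For $K\lhd G$ put $I_K=\sum_{q\in KM/M}V(q-1)$. Then $K$ acts trivially on $V/I_K=\F[G/KM]$. Lemma \ref{comm} shows that
\begin{equation}\label{triv}
K^*\text{ acts trivially on }W/I_K^*,\quad\text{where }I_K^*=\sum_{q\in KM/M}W(q-1).
\end{equation}
The module $W/I_G^*$ is simple because $V/I_G$ is. It has exponent $2$ and trivial $H$-action, so it has order $2$. In other words,
\begin{equation}\label{trace}
\text{there is exactly one non-zero $Q$-invariant linear map }W\to\F.
\end{equation}

We would like to identify $W$ with $\F[Q]$. To do so we first recover the pointwise multiplication of functions on $Q$.

Let $\widetilde D=\gp{r_1,r_2,r_3}\rtimes\gp s\cong\Z^3\rtimes\Z/2\Z$, where $s$ acts by inversion. Define an epimorphism $M\to\widetilde D^{(Q)}$ by sending $x_{0,q},\dots,x_{3,q}$ to the elements $s,r_1,r_2,r_3$ of the factor with index $q$. If each of $s,r_1,r_2,r_3$ is replaced by an arbitrary conjugate, the resulting tuple is the image of the original one under an automorphism of $\widetilde D$. Hence conjugation by $g\in G$ descends to an automorphism of $\widetilde D^{(Q)}$ taking the factor with index $q$ to the factor with index $gq$. So $\widetilde D^{(Q)}$ is a section of $G$.

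The subgroups $R_j=\gp{r_j}^{(Q)}$, $1\le j\le 3$, are $G$-submodules. They are isomorphic, because all three are induced from the same character $M\to\{\pm1\}$, given by the action on the factor with index $1$. Consider the section
$$D=\widetilde D^{(Q)}/R_2R_3\cong(\Z\rtimes\Z/2\Z)^{(Q)},$$
and let $R\le D$ be the image of $R_1$. By Lemma \ref{graph}(d), $R^*$ is a torsion-free abelian group and $(nR)^*=nR^*$ for all $n\ge1$. We have natural identifications
$$D/2R=V_0\oplus V_1,\qquad R/2R=V_1,\qquad D/R=V_0,$$
and the corresponding identifications in $H$. In particular, both $D^*/R^*$ and $R^*/2R^*$ are identified with $W$.

An element $v\in W=D^*/R^*$ acts on $R^*$ by conjugation. This action is trivial modulo $2R^*$, since $D^*/2R^*$ is abelian. Thus $v$ acts as $1-2e_v$ for a unique endomorphism $e_v$ of the abelian group $R^*$. Since $W$ is an elementary abelian $2$-group and $R^*$ is torsion-free,
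\begin{equation}\label{idem}
e_v^2=e_v,\qquad e_ve_w=e_we_v,\qquad e_{v+w}=e_v+e_w-2e_ve_w.
\end{equation}
Define $v\cdot w$ to be the image of $w\in W=R^*/2R^*$ under the map induced by $e_v$.

\begin{lem}\label{boole}
This product makes $W$ a Boolean ring, possibly without identity, on which $H$ acts by ring automorphisms. The only $H$-invariant ideals are $0$ and $W$.
\end{lem}

\begin{proof}
The product is $H$-equivariant by construction. By \eqref{idem}, it is bilinear and satisfies
\begin{equation}\label{ident}
v\cdot(w\cdot z)=w\cdot(v\cdot z),\qquad v\cdot(v\cdot z)=v\cdot z.
\end{equation}
The subgroup $2R^*/4R^*\cong R^*/2R^*=W$ is central in $D^*/4R^*$. The commutator therefore gives an alternating bilinear map $\kappa$ on $V_0^*\oplus V_1^*$ with values in $W$, and
\begin{equation}\label{kappa}
\kappa(v_0,w_1)=v\cdot w.
\end{equation}
The group $D/4R$ is a restricted direct power of the dihedral group of order $8$. The preimages in it of $V_0$, $V_1$ and $\Gr(1_{01})$ are abelian. By Lemma \ref{comm}, $\kappa$ vanishes on each of $V_0^*$, $V_1^*$ and $\{w_0+w_1\mid w\in W\}$. Expanding $\kappa(v_0+v_1,w_0+w_1)=0$ gives $v\cdot w=w\cdot v$. Now \eqref{ident} shows that the product is associative and that $v\cdot v-v$ annihilates $W$. To see that $W$ is Boolean, it remains to show that its annihilator is zero.

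If $v\cdot W=0$, then $e_vR^*=e_v^kR^*\le2^kR^*$ for all $k\ge 1$. Since $\bigcap_k2^kR^*=(\bigcap_k2^kR)^*=0$, we get $e_v=0$. Thus $v\in C^*/R^*$, where $C^*$ is the centralizer of $R^*$ in $D^*$. The group $C^*/3R^*$ is an extension of an elementary abelian $2$-group by the central subgroup $R^*/3R^*$ of exponent $3$. It is nilpotent, so it is the direct product of $R^*/3R^*$ and a characteristic $2$-subgroup. Passing back to $G$, we see that $R/3R$ has a normal complement in $C/3R$, and this complement centralizes $R/3R$. But $R/3R$ is its own centralizer in $D/3R\cong S_3^{(Q)}$. Hence $C=R$ and $v=0$.

Finally, let $J\ne0$ be an $H$-invariant ideal. Then $\sum_{v\in J}e_vR^*$ is a non-zero $H$-submodule of $R^*$, say $U^*$. Take an element of $U\le R$ with a non-zero coordinate. Subtracting its conjugate by the involution $s$ in that coordinate gives a non-zero element of $U$ supported on one coordinate. Since $G$ permutes the coordinates transitively, $nR\le U$ for some $n\ge1$, and so $nR^*\le U^*$. For $\xi\in R^*$, the element $n\xi$ thus lies in $\sum_{v\in F}e_vR^*$ for a finite set $F\subseteq J$. It is annihilated by $\prod_{v\in F}(1-e_v)$. As $R^*$ is torsion-free, this product also annihilates $\xi$, whence $\xi\in U^*$. So $U^*=R^*$, and reducing modulo $2$ gives $W=J\cdot W\le J$.
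\end{proof}

\begin{lem}\label{proper}
The group $Q$ acts on $W$ by ring automorphisms. For any $v,w\in W$, the product $v\cdot(wq)$ is non-zero for only finitely many $q\in Q$.
\end{lem}

\begin{proof}
Let $M_2$ be generated by $[M,M_1]$ and the squares in $M_1$. As $M$ is free, the commutator embeds $\bigwedge^2(M/M_1)$ in $M_1/M_2$. For $i\ne j$, the submodule $C_{ij}=[V_i,V_j]$ of $M_1/M_2$ therefore decomposes as
$$C_{ij}=\bigoplus_{q\in Q}C_{ij}(q),\qquad C_{ij}(q)=\operatorname{span}\{[p_i,(pq)_j]\mid p\in Q\},$$
and the modules $C_{ij}$ with $i<j$ are independent.

By Lemma \ref{comm}, the commutator in $H$ gives a bilinear map on $M^*/M_1^*$ with values in $M_1^*/M_2^*$, and $[S^*,T^*]\le[S,T]^*$ for all submodules $S,T\le M/M_1$. In particular, $[v_i,w_j]\in\bigoplus_qC_{ij}(q)^*$ for $v,w\in W$. Let $\Sigma_{ij}(v,w)$ be the finite set of those $q$ for which its component in $C_{ij}(q)^*$ is non-zero. Clearly $\Sigma_{ji}(w,v)=\Sigma_{ij}(v,w)^{-1}$.

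Let $i,j,k$ be distinct and let $t\in Q$. The module $[V_i,\Gr(t_{jk})]$ is the graph of the isomorphism
$$\tau\colon C_{ij}\to C_{ik},\qquad [p_i,p'_j]\mapsto[p_i,(p't)_k],$$
which takes $C_{ij}(q)$ onto $C_{ik}(qt)$. Hence $[v_i,w_j-(wt)_k]\in\Gr(\tau^*)$, that is, $\tau^*[v_i,w_j]=[v_i,(wt)_k]$. By Lemma \ref{graph}(a),
$$\Sigma_{ik}(v,wt)=\Sigma_{ij}(v,w)\,t.$$
Taking $t=1$ and using the symmetry above, we see that $\Sigma=\Sigma_{ij}$ does not depend on $i,j$. It then follows that
\begin{equation}\label{supp}
\Sigma(vq,wt)=q^{-1}\Sigma(v,w)\,t\qquad\text{for all }q,t\in Q.
\end{equation}

The map $M\to D/4R$ factors through $M/M_2$, and its kernel meets $C_{01}$ in $\bigoplus_{q\ne1}C_{01}(q)$. Hence the kernel of $M^*/M_2^*\to D^*/4R^*$ meets $C_{01}^*$ in $\bigoplus_{q\ne1}C_{01}(q)^*$. By \eqref{kappa},
$$v\cdot w=0\quad\Longleftrightarrow\quad1\notin\Sigma(v,w).$$
Together with \eqref{supp}, this proves the finiteness assertion. It also shows that $Q$ preserves the relation $v\cdot w=0$. In a Boolean ring, $v\le w$ holds if and only if every element annihilating $w$ annihilates $v$, and the product is the infimum for this order. Hence $Q$ preserves the product.
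\end{proof}

\begin{lem}\label{torsor}
There is an epimorphism $\psi\colon H\to Q$ such that $\psi(K^*)\le KM/M$ for all $K\lhd G$.
\end{lem}

\begin{proof}
Let $\Omega$ be the set of non-zero ring homomorphisms $W\to\F$. By Stone's theorem these separate the elements of $W$, so we can view $W$ as a ring of functions on $\Omega$. The group $Q$ acts on $\Omega$ by $(q\chi)(w)=\chi(wq)$.

This action is free. Indeed, if $q\chi=\chi$, then the ideal generated by $W(q-1)$ is $H$-invariant and lies in $\ker\chi$. It is zero by Lemma \ref{boole}, so $V(q-1)=0$ and $q=1$.

Every $w\in W$ has finite support on each orbit $Q\chi$. To see this, choose $v$ with $\chi(v)=1$ and apply Lemma \ref{proper} to the products $v\cdot(wq)$. Moreover, for any two distinct points of $\Omega$, some element of $W$ is $1$ at the first and $0$ at the second. Taking a finite product of such elements, we find for any $\chi,\chi'\in\Omega$ an element of $W$ that is $1$ at $\chi$ and $0$ at all other points of $Q\chi\cup Q\chi'$. Consequently, summation over an orbit is a non-zero $Q$-invariant linear map $W\to\F$, and different orbits give different maps. By \eqref{trace}, there is only one orbit.

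Fix $\chi\in\Omega$. We have shown that $w\mapsto\sum_q\chi(wq^{-1})\,q$ is an isomorphism of right $\F[Q]$-modules $W\to\F[Q]$, which takes the product of $W$ to the pointwise product. Under this identification $H$ permutes the atoms $q\in Q$ of the Boolean ring and commutes with right translations. So it acts by left translations, through a homomorphism $\psi\colon H\to Q$. The span of $\psi(H)$ is an $H$-invariant ideal, and hence $\psi$ is onto. Finally, \eqref{triv} says that $\psi(K^*)$ acts trivially on $\F[G/KM]$. This means that $\psi(K^*)\le KM/M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quot}]
Let $\psi$ be given by Lemma \ref{torsor}. Suppose first that $M\le K\lhd G$ and $G/K\in\AH$. The composition $\psi_K\colon H\to Q\to G/K$ has kernel $L^*$ for some $L\ge K$. We claim that $L=K$.

Choose $h\in H$ with $\psi_K(h)\ne1$. Since $H$ is the join of the subgroups $\nc t^*$, $t\in G$, we have $h\in\nc{t_1,\dots,t_k}^*$ for some $t_1,\dots,t_k\in G$. If $L\ne K$, then Lemma \ref{suppl}, applied in $G/K$, gives a normal subgroup $J\ge K$ such that $\psi_K(h)\notin J/K$ and all $t_j$ lie in $LJ$. But then $h\in L^*J^*$, so $\psi_K(h)\in\psi_K(J^*)\le J/K$. This contradiction proves the claim.

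Thus $\psi^{-1}(K/M)=K^*$ for all such $K$. In particular, $\ker\psi=M^*$. By Lemma \ref{joins} applied to $Q$, every normal subgroup of $G$ containing $M$ is a join of such subgroups. Therefore $\psi(K^*)=\psi((KM)^*)=KM/M$ for every $K\lhd G$.
\end{proof}

\section{Lifting homomorphisms from Dehn fillings}\label{global}

Let $G\in\AH$, let $X$ be admissible, and let $a$ be a special element. Let $Z$ be the graph $\Gamma(G,X)$. The stabilizer of the cylinder $Y_a$ is $\gp a$. By acylindricity, the constant $\Delta$ associated with the conjugates of $\gp{a^n}$ is finite (see \cite[Section 6]{DGO}), and it does not depend on $n$. We rescale $Z$ so that $\delta\le\delta_0$ and $\Delta\le\Delta_0$.

Choose numbers $\rho_i\ge\rho_0$ tending to infinity, and positive integers $n_i$ such that $n_i$ divides $n_{i+1}$ and $n_i\ell(a)\ge10\pi\sinh\rho_i$. Put
$$N_i=\nc{a^{n_i}},\qquad G_i=G/N_i.$$
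By Lemma \ref{joins}, we can also arrange that $G_i\in\AH$ for all $i$. We call homomorphisms $\psi_i\colon H\to G_i$ \emph{compatible} if they commute with the projections $G_{i+1}\to G_i$.

\begin{prop}\label{lift}
Let $H$ be a group and let $\psi_i\colon H\to G_i$ be compatible epimorphisms. Suppose that for every $h\in H\setminus\{1\}$ there is $g\in G\setminus\{1\}$ such that $gN_i\in\nc{\psi_i(h)}$ for all $i$. Then there is a homomorphism $\theta\colon H\to G$ whose composition with $G\to G_i$ is conjugate to $\psi_i$ for every $i$.
\end{prop}

Let $\dot Z_i$ be the cone-off of $Z$ of radius $\rho_i$. By Theorem \ref{sc}, $G_i$ acts on the $\delta_1$-hyperbolic space $Z_i=\dot Z_i/N_i$, whose metric we denote by $d_i$. We call the image of $Z$ the \emph{thick part} of $Z_i$, and write $o$ for the image of the vertex $1$. Word length with respect to $X$, in $G$ or in $G_i$, is denoted by $|\cdot|$. Theorem \ref{sc} and \eqref{compare} have the following consequences.
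\begin{enumerate}
\item[(L1)] The minimal length of a non-trivial element of $N_i$ tends to infinity. In particular, $\bigcap_iN_i=1$.
\item[(L2)] For $g\in G_i$, an upper bound on either of $|g|$ and $d_i(o,go)$ gives an upper bound on the other, uniformly for all sufficiently large $i$.
\end{enumerate}
We begin by showing that, away from the cones, the actions are acylindrical uniformly in $i$.

\begin{lem}\label{acyl}
For every $\e\ge1$ there are $R\ge4\e$ and $B\in\NN$ such that the following hold for all sufficiently large $i$ and all $x\in Z_i$.
\begin{enumerate}
\item[(a)] If $x$ is at distance greater than $\e$ from the thick part, then the elements of $G_i$ moving $x$ by at most $\e$ lie in one cyclic subgroup.
\item[(b)] Otherwise, for any $y$ with $R\le d_i(x,y)\le2R$, at most $B$ elements of $G_i$ move both $x$ and $y$ by at most $\e$.
\end{enumerate}
\end{lem}

\begin{proof}
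Lift $x$ to $\tilde x\in\dot Z_i$. In case (a), each element in question has a lift to $G$ that moves $\tilde x$ by less than $\dot d(\tilde x,Z)$. Such lifts preserve the open cone containing $\tilde x$, and so lie in one conjugate of $\gp a$.

For (b), put $\e'=\pi\sinh(5\e/2)$. Let $R',B'$ be the acylindricity constants of $Z$ for $\e'$, and set $R=R'+4\e$. Non-trivial elements of $N_i$ move points of $Z$ by at least $\rho_i/5$ in $\dot Z_i$. Thus, for large $i$, the ball of radius $10R$ about $\tilde x$ projects isometrically onto the corresponding ball about $x$. Let $\tilde y$ be the lift of $y$ to this ball. Each element to be counted has a lift $g\in G$ moving both $\tilde x$ and $\tilde y$ by at most $\e$.

Choose $x'\in Z$ within $2\e$ of $\tilde x$. By \eqref{compare}, $d(x',gx')\le\e'$. If $\dot d(\tilde y,Z)>\e$, then all these lifts lie in one conjugate of $\gp a$, and there are at most $2\e'/\ell(a)+1$ of them. Otherwise choose $y'\in Z$ within $2\e$ of $\tilde y$. Then $d(y',gy')\le\e'$ and $d(x',y')\ge R'$, so there are at most $B'$ lifts.
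\end{proof}

We use two standard facts about isometries of a $\delta_1$-hyperbolic length space (compare the proof of \cite[Proposition 6]{BeF}). Both come from the observation that an isometry moving a long segment along itself acts on it as a translation, up to an error depending only on $\delta_1$. There is $\e=\e(\delta_1)\ge1$ for which the following hold.
\begin{enumerate}
\item[(H1)] An isometry $v$ with $\ell=\ell(v)\ge\e$ has a continuous quasi-axis $\gamma$ such that, for all $s,t\in\mathbb R$ and $k\in\Z$,
$$\big|d(\gamma(s),\gamma(t))-|s-t|\big|\le\e,\qquad d(v^k\gamma(t),\gamma(t+k\ell))\le\e.$$
Suppose that the $5\delta_1$-neighbourhoods of $Y_v$ and $gY_v$ intersect in a set of diameter greater than $(m+5)\ell$, where $m\in\NN$. Choose $u=gv^{\pm1}g^{-1}$ translating this overlap in the same direction as $v$. Then for some $t_0$ the elements $v^{-k}u^k$, $0\le k\le m$, move each point of $\gamma([t_0,t_0+2\ell])$ by at most $\e$.
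\item[(H2)] Suppose that two isometries move both endpoints of a $(1,1)$-quasi-geodesic by at most $C$. Then their commutator moves by at most $\e$ each point of this path that is at distance at least $10(C+\e)$ from the endpoints.
\end{enumerate}
We fix this $\e$, and the constants $R,B$ given for it by Lemma \ref{acyl}.

\begin{lem}\label{deep}
There are $n\in\NN$ and $\ell_0,c>0$ such that the following holds for all sufficiently large $i$. If $v\in G_i$ has translation length $\ell\ge\ell_0$ on $Z_i$, then $d_i(o,go)\ge c\ell$ for every non-trivial $g\in\nc{v^n}$.
\end{lem}

\begin{proof}
Let $n$ be a multiple of $B!$ such that $n\Delta_0/(B+5)\ge10\pi\sinh\rho_0$. Assume that $\ell\ge2R$. We first show that the family of conjugates of $\gp{v^n}$ satisfies $\Delta\le(B+5)\ell$.

Suppose that the neighbourhoods of $Y_v$ and $gY_v$ have a larger intersection, and let $\gamma,u,t_0$ be as in (H1) with $m=B$. The complement of the thick part is a disjoint union of bounded open sets, so $\gamma$ meets the thick part. Applying a power of $v$, we find $t\in[t_0,t_0+\ell]$ such that $\gamma(t)$ is within $\e$ of the thick part. Lemma \ref{acyl}(b) applies to $\gamma(t)$ and $\gamma(t+3R/2)$. It shows that two of the elements $v^{-k}u^k$, $0\le k\le B$, coincide. Hence $u^k=v^k$ for some $1\le k\le B$, and so $u^n=v^n$. Thus $g$ normalizes $\gp{v^n}$ and preserves $Y_v$, which means that the two pairs are equal. This proves the bound on $\Delta$.

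Now multiply the metric of $Z_i$ by $\Delta_0/((B+5)\ell)$. If $\ell$ exceeds a constant independent of $i$, the new space is $\delta_0$-hyperbolic. All the hypotheses of Theorem \ref{sc} then hold with $\rho=\rho_0$. Returning to the original scale gives the lemma with $c=\rho_0(B+5)/(5\Delta_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
\emph{Step 1: translation lengths are bounded.} Fix $h\in H$ and suppose that the numbers $\ell(\psi_i(h))$ are unbounded. Let $n$ be as in Lemma \ref{deep}. Then $h^n\ne1$, so there is $g\in G\setminus\{1\}$ whose image lies in $\nc{\psi_i(h)^n}$ for all $i$. This image is non-trivial for large $i$, and it moves $o$ by a bounded amount. This contradicts Lemma \ref{deep}.

\emph{Step 2: choice of base points.} The group $G_1$ contains a non-abelian free subgroup. So there is a finite set $S\subset H$ such that the elements $\psi_1([s,t])$, $s,t\in S$, take more than $B$ values and do not all commute. By compatibility, the same holds for every $\psi_i$.

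Let $T\supseteq S$ be a finite subset of $H$. By \cite[Theorem 1.4]{BrF}, the minimal joint displacement of a finite set of isometries of a hyperbolic space is bounded in terms of the hyperbolicity constant and the translation lengths of products of at most two of them. (That theorem is stated for geodesic spaces. We apply it to the graph joining points of $Z_i$ at distance at most $1$, which is uniformly and equivariantly quasi-isometric to $Z_i$.) By Step 1, there are $C\ge1$ and points $x_i\in Z_i$ moved at most $C$ by all elements of $\psi_i(T)$. These elements do not all commute. By Lemma \ref{acyl}(a), applied with $C$ in place of $\e$, the point $x_i$ is within $C$ of the thick part for large $i$. After increasing $C$, we may therefore assume that $x_i\in G_io$.

Next, for each $C$, the set of points moved at most $C$ by all of $\psi_i(S)$ has diameter bounded uniformly for large $i$. Indeed, if two such points are far enough apart, then (H2) gives points $x,y$ with $R\le d_i(x,y)\le2R$ that are moved at most $\e$ by all $\psi_i([s,t])$. Both alternatives of Lemma \ref{acyl} contradict the choice of $S$.

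Let $c_io$, with $c_i\in G_i$, be the points obtained for $T=S$. The points obtained for $T=S\cup\{h\}$ stay at bounded distance from them. By (L2),
\begin{equation}\label{bounded}
\sup_i|c_i^{-1}\psi_i(h)c_i|<\infty\qquad\text{for every }h\in H.
\end{equation}

\emph{Step 3: passage to the limit.} For $j\ge i$ we use the same letter for an element of $G_j$ and its image in $G_i$. Projections do not increase word length. Hence the displacement of the point $c_jo\in Z_i$ under $\psi_i(S)$ is bounded independently of $i$ and $j$. By Step 2 and (L2), there are $r$ and $i_0$ such that
$$|c_i^{-1}c_j|\le r\ \text{ in }G_i\qquad\text{whenever }j\ge i\ge i_0.$$
Increase $i_0$ so that $N_{i_0}$ has no non-trivial element of length at most $3r$. For $j\ge i_0$, choose $f_j\in G$ with $|f_j|\le r$ and $c_jf_j=c_{i_0}$ in $G_{i_0}$. Put $b_j=c_jf_j\in G_j$. For $k\ge j$, the element $b_j^{-1}b_k\in G_j$ has length at most $3r$ and trivial image in $G_{i_0}$. It is therefore trivial, so the sequence $(b_j)$ is compatible with the projections.

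For $h\in H$, the elements $b_j^{-1}\psi_j(h)b_j$ now form a compatible sequence, and their lengths are bounded by \eqref{bounded}. By (L1), their shortest lifts to $G$ are eventually equal to a single element $\theta(h)$. Since $\bigcap_iN_i=1$, the map $\theta$ is a homomorphism. It has the required property by construction.
\end{proof}

\section{Isomorphisms of normal subgroup lattices}

\begin{lem}\label{embed}
Let $G\in\AH$, let $H$ be a group, and let $N\mapsto N^*$ be an isomorphism $\cN(G)\to\cN(H)$. There is a monomorphism $\theta\colon H\to G$ such that $\theta(K^*)\le K$ for all $K\lhd G$. Moreover, $H\in\AH$.
\end{lem}

\begin{proof}
Choose $X$ and $a$ by Proposition \ref{framed}, and define $N_i$ and $G_i$ as in Section \ref{global}. Each $N_i$ contains a framed subgroup. Composing the map of Proposition \ref{quot} with the projection to $G_i$, we obtain epimorphisms $\psi_i\colon H\to G_i$ such that
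$$\ker\psi_i=N_i^*,\qquad\psi_i(K^*)=KN_i/N_i\quad\text{for all }K\lhd G.$$
The composition of $\psi_{i+1}$ with $G_{i+1}\to G_i$ has the same two properties. It therefore differs from $\psi_i$ by a normal automorphism of $G_i$, which is inner by Theorem \ref{ams}. Conjugating $\psi_2,\psi_3,\dots$ in turn, we can make the $\psi_i$ compatible.

If $h\in H\setminus\{1\}$, then $\nc h=K^*$ for some $K\ne1$, and $\nc{\psi_i(h)}=KN_i/N_i$. So Proposition \ref{lift} applies, with any $g\in K\setminus\{1\}$. The resulting homomorphism $\theta\colon H\to G$ is injective, since $\bigcap_iN_i^*=1$. It satisfies $\theta(K^*)\le\bigcap_iKN_i$ for all $K\lhd G$. By Lemma \ref{joins}, every normal subgroup of $G$ is a join of subgroups $K$ for which this intersection is $K$. Hence $\theta(K^*)\le K$ for all $K\lhd G$.

In particular, $\theta(H)$ meets every $N_i$ non-trivially. By (L1), its acylindrical action on $\Gamma(G,X)$ has unbounded orbits. The group $H$ is not virtually cyclic, since it maps onto $G_1$. Thus $H$ is acylindrically hyperbolic. Finally, a non-trivial normal subgroup of $G$ contains a special element $u$, and by Theorem \ref{fill} it properly contains $\nc{u^m}$ for large $m$. So $G$ has no minimal non-trivial normal subgroup, and neither has $H$. It follows that $H\in\AH$.
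\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $K^*=\Phi(K)$ and let $\theta\colon H\to G$ be given by Lemma \ref{embed}. Since $H\in\AH$, the lemma also applies to $\Phi^{-1}$. It gives a monomorphism $\alpha\colon G\to H$ with $\alpha(K)\le K^*$ for all $K\lhd G$. Then
$$\theta\alpha(K)\le\theta(K^*)\le K.$$
By Theorem \ref{ams}, $\theta\alpha$ is an inner automorphism of $G$. Hence both inclusions are equalities. As $\theta$ is injective, $\alpha(K)=K^*$ for all $K$, and the case $K=G$ shows that $\alpha$ is onto. Two isomorphisms inducing $\Phi$ differ by a normal automorphism of $G$, which is inner by Theorem \ref{ams}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
The first corollary is immediate from Theorem \ref{main}, since $n$-generated marked groups correspond to normal subgroups of $F_n$. The fundamental groups in the second corollary are torsion-free, non-elementary and relatively hyperbolic, so they belong to $\AH$. Part (a) now follows from the Dehn--Nielsen--Baer theorem, and part (b) from Mostow--Prasad rigidity.
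\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $\Phi\colon\cN(G)\to\cN(H)$ be an isomorphism. We have $G/E(G)\in\AH$ by \cite[Lemma 5.10]{Hull}. Applying Theorem \ref{main} to the normal subgroups containing $E(G)$ gives $G/E(G)\cong H/\Phi(E(G))$. This group has no non-trivial finite normal subgroup, so $E(H)\le\Phi(E(G))$. The same argument for $\Phi^{-1}$ gives the opposite inclusion.
\end{proof}

\begin{rem}
A direct decomposition of a group can be read from its lattice of normal subgroups. Hence finite direct products of groups from $\AH$ are also determined by their lattices. The full conclusion of Theorem \ref{main}, however, can fail for them. The map $N\mapsto\{(x,y^{-1})\mid(x,y)\in N\}$ is a non-trivial automorphism of $\cN(F_2\times F_2)$ that fixes all normal subgroups of both factors. By Theorem \ref{ams}, a group automorphism inducing it would be inner, which is impossible.
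\end{rem}

\end{document}
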